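# The quantum Boltzmann equation from the many-body dynamics of weakly interacting lattice fermions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the nonlinear quantum Boltzmann equation from the exact Schrödinger dynamics of a homogeneous lattice Fermi gas in the weak coupling limit. The gas has positive density and may start far from equilibrium. The result holds for times up to $T_0\lambda^{-2}$, with $T_0>0$ independent of the coupling $\lambda$, and nothing is assumed about the state at positive times. In dimensions $d\ge2$ we treat fixed two-body interactions that vanish on degenerate collisions. In dimensions $d\ge6$ we treat every rapidly decaying pair potential, with a cutoff that disappears as $\lambda\to0$. The proof controls perturbation theory up to order $1/\lambda$ by comparison with a Gaussian model whose diagrams are all nonnegative.

## 1. Introduction

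### 1.1 The problem and earlier results

Chen and Rodnianski [CR] derived a linear Boltzmann equation for a Fermi gas in a weak random potential, with the interaction treated in the Hartree–Fock approximation. They pointed to the truly interacting gas, without disorder, as a prominent open problem. For that gas, the momentum distribution is conjectured to solve the equation of Nordheim and Uehling–Uhlenbeck at times of order $\lambda^{-2}$.

The main earlier results are these.

- Hugenholtz [H], Ho–Landau [HL], Benedetto–Castella–Esposito–Pulvirenti [BCEP] and Lukkarinen–Spohn [LS1] analysed terms of the perturbation series without controlling its remainder.
- The derivations of Erdős–Salmhofer–Yau [ESY] and X. Chen–Holmer [CH] assume unproved properties of the evolved state.
- Cárdenas–Chen [CC] identified the collision operator, with full error control, as a small first correction in a different scaling.
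- Madsen–Nam–Spohn–Tran [MNST], extending [LS2], reached short kinetic times for $d\ge4$. They computed the damping of the two-point time correlation **in thermal equilibrium**, and they describe the nonequilibrium statement as a long-standing problem.

For classical waves, the analogous conjecture was proved by Deng and Hani [DH]. To my knowledge, Theorem 1 is the first unconditional derivation of the nonlinear equation, on the kinetic time scale, from the dynamics of interacting fermions.

### 1.2 The model

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$, with normalized measure, and $\mathbb T_L=(2\pi/L)\mathbb Z/2\pi\mathbb Z$. We consider spinless fermions on $(\mathbb Z/L\mathbb Z)^d$, with $\{a_k,a_{k'}^*\}=\delta_{kk'}$ for $k,k'\in\mathbb T_L^d$, and

$$H=\sum_kE(k)a_k^*a_k+\frac{\lambda}{4L^d}\sum_{k_1+k_2=k_3+k_4}W(k_1,k_2,k_3,k_4)\,a_{k_1}^*a_{k_2}^*a_{k_4}a_{k_3}.$$

Split the coordinates into two nonempty groups, so that $d=d_1+d_2$ and $k=(k^1,k^2)$. Assume

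$$E(k)=E_1(k^1)+E_2(k^2),\qquad W=D_1D_2W_0 .$$

The functions $E_j$ are smooth and real. The function $W_0$ is smooth on $\mathbb T^{4d}$. On the set $k_1+k_2=k_3+k_4$ it is antisymmetric in $k_1,k_2$, and it is complex conjugated when $(k_1,k_2)$ and $(k_3,k_4)$ are exchanged. A real even pair potential $v$ gives $W_0=\hat v(k_1-k_3)-\hat v(k_1-k_4)$.

The factors $D_j$ are of one of two kinds.

**(A) Fixed interaction, $d\ge2$.** The $E_j$ are arbitrary, and
$$D_j=\prod_{1\le a<b\le4}|\nabla E_j(k_a^j)-\nabla E_j(k_b^j)|^2 .$$

**(B) Vanishing cutoff, $d_1,d_2\ge3$.** Here $E$ is the symbol of nearest-neighbour hopping, the sum of $2\cos$ of the coordinates. Fix $0<\beta<1/2$ and a real $\chi\in C_c^\infty(\mathbb R)$ equal to $1$ on $[0,1]$. With $\phi(K)=1-\chi(\lambda^{-\beta}\operatorname{dist}(K,0))$, put
$$D_j=\phi(k_1^j-k_3^j)\,\phi(k_1^j-k_4^j)\,\phi\big(k_1^j+k_2^j-(\pi,\dots,\pi)\big).$$

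Class (A) contains every smooth $W$ with the above symmetries that vanishes near the zero set of $D_1D_2$. For nearest-neighbour hopping this set has measure zero, and every trigonometric polynomial $W_0$ gives a finite-range interaction.

Put $W_*=W$ in case (A) and $W_*=W_0$ in case (B). Write $k_4=k_1+k_2-k_3$, $F_a=F(k_a)$ and $\Omega=E(k_1)+E(k_2)-E(k_3)-E(k_4)$. The quantum Boltzmann equation is

$$\partial_TF=\mathcal C(F),\qquad \mathcal C(F)(k_1)=\pi\int|W_*|^2\,\delta(\Omega)\,\mathcal U(F)\,dk_2\,dk_3,\tag{1.1}$$

$$\mathcal U(F)=(1-F_1)(1-F_2)F_3F_4-F_1F_2(1-F_3)(1-F_4).$$

Lemma 4 defines the delta function and shows that $\mathcal C$ is a bounded polynomial map on $C(\mathbb T^d)$. Thus (1.1) has a unique local solution, analytic in $T$.

### 1.3 Results

Let $\omega_F$ be the gauge-invariant quasi-free state with $\omega_F(a_k^*a_{k'})=\delta_{kk'}F(k)$.

**Theorem 1.** *Assume (A) or (B). Let $F\in C^\infty(\mathbb T^d)$ satisfy $0<F<1$, and let $F_T$ solve (1.1) with initial value $F$. There is $T_0>0$ such that the following holds. Let $\lambda\to0$ with $\lambda^{-4}\le L\le\lambda^{-A}$, for any fixed $A>4$, and put $t=T\lambda^{-2}$. Then*

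$$\sup_{0\le T\le T_0}\ \max_{k\in\mathbb T_L^d}\big|\omega_F(e^{itH}a_k^*a_ke^{-itH})-F_T(k)\big|\longrightarrow0.\tag{1.2}$$

*Moreover, for every fixed local observable $O$, uniformly in $T\le T_0$,*

$$\omega_F(e^{itH}Oe^{-itH})\longrightarrow\omega_{F_T}(O),\tag{1.3}$$

*where the right side is the quasi-free state on $\mathbb Z^d$.*

**Corollary 2.** *In case (A), if $E$ and $W$ are trigonometric polynomials, (1.3) also holds for the infinite system on $\mathbb Z^d$.*

In case (B) the limit has the full Born cross-section $|\hat v(k_1-k_3)-\hat v(k_1-k_4)|^2$.

The theorem has three main limitations. The kinetic time is short, as in Lanford's theorem. The gas is homogeneous. A pair potential with no cutoff at all is not covered: the factors $D_j$ remove exact forward scattering, and with it the Hartree–Fock energy shift. The equilibrium result [MNST] needs no cutoff and is not implied by ours.

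### 1.4 Method

Fermion fields are bounded, so the Heisenberg equation is stable with a loss $e^{C\lambda t}=e^{CT/\lambda}$. We beat this loss with an approximate solution whose error is $e^{-c/\lambda}$. This requires summing all diagrams up to order $c/\lambda$.

At fixed times, each diagram is a sum of products $\mathcal I_1\mathcal I_2$ over the two groups of coordinates. The sum of $\int|\mathcal I_j|^2$ over all diagrams is a moment of a polynomial in *commuting* Gaussian variables. We bound it by concentration of measure, so no diagrams need to be counted.

The tree expansion is the one used in [DH]. Replacing diagram counting by Gaussian concentration is inspired by work on the Anderson model [BDH]. Tensor flattenings are used in related ways in [DNY, BLNvH].

**Conventions.** We will choose small constants $\nu,T_0\in(0,1]$. Put
$$N=\lfloor\nu/\lambda\rfloor,\qquad P=16N.$$
All times lie in $[0,T_0\lambda^{-2}]$. Constants $C$ are independent of $\lambda,L,\nu,T_0$, and $\lambda$ is small in terms of all fixed parameters. We write $\omega=\omega_F$ and $\langle\tau\rangle=1+|\tau|$.

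## 2. The vertex

Fix $j\in\{1,2\}$ and put $r=d_j$. When working within this group of coordinates we drop the index $j$ from $E$, $D$ and $\Omega$. Define a tensor with four indices in $\mathbb T_L^r$, called *slots*:

$$V(s)_{k_1k_2k_3k_4}=L^{-r}\,\mathbf 1(k_1+k_2=k_3+k_4)\,D\,e^{is\Omega}.$$

Its complex conjugate is the same tensor with slots $(1,2)$ and $(3,4)$ exchanged. Also,

$$V(s)=0\quad\text{if }k_a=k_b\text{ for some }a\in\{1,2\},\ b\in\{3,4\}.\tag{2.1}$$

The *Wiener norm* of a function is the $\ell^1$ norm of its Fourier coefficients. That of $D$ is bounded uniformly in $\lambda$. A *shift* is a factor $e^{iy\cdot k}$, $y\in\mathbb Z^r$, attached to an index.

In all contractions, a slot in $\{1,2\}$ is joined to a slot in $\{3,4\}$. Two vertices joined by three edges form a *melon*. A melon acts on its outer momentum as multiplication by

$$\Sigma(\tau,k)=L^{-2r}\sum_{\text{two free momenta}}D^2e^{i\tau\Omega}\cdot(\text{shifts}),$$

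where $\tau$ is the difference of the two times.

A *flattening* of a tensor is the matrix obtained by dividing its indices into inputs and outputs. Contracting tensors along an acyclic orientation is a composition of flattenings tensored with identities. The norm of the result is therefore at most the product of their norms.

The *doubled vertex* of a time interval $I$ is
$$X_I=\lambda\int_IV(s)\otimes\overline{V(s)}\,ds .$$
It has four indices of the form $\xi=(k,k')$, each taking $M=L^{2r}$ values.

Put $\gamma(\tau)=\langle\tau\rangle^{-1}$ in case (A) and $\gamma(\tau)=\langle\lambda^\beta\tau\rangle^{-1/3}$ in case (B). Then

$$\zeta:=\lambda\int_0^{\lambda^{-2}}\gamma(\tau)^2d\tau\le\begin{cases}\lambda&\text{in case (A)},\\ C\lambda^{(1-2\beta)/3}&\text{in case (B)}.\end{cases}$$

Let $\epsilon=(1,1,-1,-1)$. For two slots $a,b$, fix $K=\epsilon_ak_a+\epsilon_bk_b$, and regard $\Omega_{ab}=\epsilon_aE(k_a)+\epsilon_bE(k_b)$ as a function of $p=k_a$. In case (A) let $q_{ab}=|\nabla E(k_a)-\nabla E(k_b)|^2$. In case (B) let $q_{ab}$ be the indicator that the factor of $D$ depending on $K$ is nonzero.

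**Lemma 3.** *Let $|\tau|\le\lambda^{-2}$.*

*(a) We have $\big|L^{-r}\sum_pq_{ab}\,\varphi(p)\,e^{i\tau\Omega_{ab}}\big|\le C\|\varphi\|\gamma(\tau)$. The norm is the $C^1$ norm in case (A) and the Wiener norm in case (B).*

*(b) For fixed shifts, $|\Sigma(\tau,k)|\le C\langle\tau\rangle^{-1}$. The same bound holds for the norm of two vertices joined by two edges, with one input and one output at each vertex.*

*(c) The $1|3$ flattenings of $X_I$ have norm at most $C\lambda|I|^{1/2}$. The $2|2$ flattenings have norm at most $C\zeta$.*

*Proof.* (a) In case (A),
$$q_{ab}e^{i\tau\Omega_{ab}}=(i\tau)^{-1}\nabla\Omega_{ab}\cdot\nabla e^{i\tau\Omega_{ab}} .$$
One integration by parts bounds the corresponding integral. The Riemann sum error is at most $C\|\varphi\|\langle\tau\rangle/L\le C\|\varphi\|\langle\tau\rangle^{-1}$.

In case (B), $\Omega_{ab}$ is a sum of sinusoids in the separate coordinates of $p$. If $q_{ab}\ne0$, one of them has amplitude at least $c\lambda^\beta$. Expand $\varphi$ in a Fourier series and use the Bessel function bound $\sup_y|J_y(z)|\le C\langle z\rangle^{-1/3}$. Since $|J_y(z)|\le(|z|/2)^{|y|}/|y|!$ and $|z|\le4\lambda^{-2}\ll L$, this bound survives periodization in $y$.

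(b) In case (A), apply (a) to the loop formed by two parallel edges. The sum of the two vertex functions $\Omega$ does not depend on the loop momentum. For the double edge, conclude with the Schur test: by momentum conservation, each row and column has at most $L^r$ nonzero entries, each of size at most $CL^{-r}\langle\tau\rangle^{-1}$.

In case (B), the free propagator $G_\tau$ in position space satisfies

$$\|G_\tau\|_2=1,\qquad\|G_\tau\|_\infty\le C\langle\tau\rangle^{-r/3}\le C\langle\tau\rangle^{-1}.\tag{2.2}$$

Expand the factors $D$ into shifts and pass to position space. Up to unitaries, the melon is convolution with a product of three translated propagators. The double edge is multiplication by a product of two. Both bounds follow from (2.2).

(c) For a $1|3$ flattening, contracting $V(s)$ with $\overline{V(s')}$ gives a melon. The squared norm is therefore at most $C\lambda^2\iint_{I^2}\langle s-s'\rangle^{-2}\le C\lambda^2|I|$.

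For the flattening $ab|ce$, write $D=q_{ab}q_{ce}R$ with $R$ of bounded Wiener norm, and expand $R$ into shifts. Define
$$(\mathcal J_{ab}(s)\Phi)(K)=L^{-r/2}\sum_pq_{ab}\,e^{is\Omega_{ab}}\Phi(k_a,k_b).$$
By (a), $\|\mathcal J_{ab}(s)\mathcal J_{ab}(s')^*\|\le C\gamma(s-s')$. The $TT^*$ argument and Young's inequality give
$$\lambda\int_I\big\|\big(\mathcal J_{ab}(s)\otimes\overline{\mathcal J_{ab}(s)}\big)\Phi\big\|^2ds\le C\zeta\|\Phi\|^2.$$
Up to shifts, $V(s)$ pairs the output of $\mathcal J_{ab}(s)$ at $K$ with that of $\mathcal J_{ce}(s)$ at $-K$. Cauchy–Schwarz finishes the proof. ∎

The next lemma involves all $d$ coordinates.

**Lemma 4.** *There is a bounded linear map $\mathcal Q:C(\mathbb T^{4d})\to C(\mathbb T^d)$ with the following property. For fixed $\Phi$, fixed $\varepsilon\in(0,1]$, and $|I|=\varepsilon\lambda^{-2}$,*

$$\frac{\lambda^2}{2L^{2d}}\sum_{k_2,k_3}(D_1D_2)^2\Big|\int_Ie^{is\Omega}ds\Big|^2\Phi\ \longrightarrow\ \varepsilon\,\mathcal Q[\Phi](k_1)\tag{2.3}$$

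*uniformly in $k_1$. The left side is bounded by $C\varepsilon\|\Phi\|_\infty$.*

*Proof.* If $\Phi$ is a product of shifts, the left side equals
$$\frac\varepsilon2\int(1-|\tau|/|I|)_+\,\Sigma_1(\tau,k_1^1)\,\Sigma_2(\tau,k_1^2)\,d\tau .$$
The integrand is $O(\langle\tau\rangle^{-2})$. For bounded $\tau$, $\Sigma_j$ converges uniformly to the corresponding integral. In case (B) the factor $D_j$ is replaced by $1$ in this limit, because $D_j\neq1$ only on a vanishing fraction of the terms. Dominated convergence proves (2.3) for trigonometric polynomials. Positivity and the case $\Phi=1$ give the uniform bound, and density gives the rest. ∎

Since $|I|^{-1}|\int_Ie^{is\Omega}ds|^2$ approximates $2\pi\delta(\Omega)$, the precise meaning of (1.1) is $\mathcal C(F)=\mathcal Q[|W_0|^2\mathcal U(F)]$.

## 3. Perturbation theory and a positive majorant

The fields $\psi_k(t)=e^{itE(k)}e^{itH}a_ke^{-itH}$ satisfy

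$$\psi_{k_1}(t)=a_{k_1}-\frac{i\lambda}{2L^d}\int_0^t\sum_{k_2,k_3}We^{is\Omega}\,\psi_{k_2}^*(s)\psi_{k_4}(s)\psi_{k_3}(s)\,ds.\tag{3.1}$$

Let $\psi_k^{(n)}$ be the term with $n$ vertices in the iteration of (3.1). It is a sum over ternary trees with $n$ vertices, of which there are at most $7^n$. The $2n+1$ leaves carry an ordered product of operators $a$ and $a^*$.

A *field* means $\varphi=\sum_kf(k)\psi_k(t)$ or its adjoint, where $f=f_1\otimes f_2$ and the $f_j\in\ell^2(\mathbb T_L^{d_j})$ are unit vectors. Then $\|\varphi\|=1$. Examples are $\psi_k(t)$ and $a_x(t)=e^{itH}a_xe^{-itH}$ for a lattice site $x$. We write $\varphi^{(n)}$ for the term of order $n$.

Let $\rho$ be the density matrix of $\omega$, and set
$$b^{(n)}=\rho^{-1/2}\varphi^{(n)}\rho^{1/2},\qquad Z_n=b^{(n)}b^{(n)*}+b^{(n)*}b^{(n)} .$$
This conjugation multiplies $a_k$ by $h(k)=(F(k)/(1-F(k)))^{1/2}$ and $a_k^*$ by $h(k)^{-1}$. In particular $\|b^{(0)}\|\le C$.

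**Proposition 5.** *There are constants $C_0,C_1$ such that, with $\theta=C_1(\sqrt{T_0}+\nu)$, fields at a common time satisfy*

$$|\omega(\varphi_1^{(n_1)}\cdots\varphi_m^{(n_m)})|\le C_m\,\theta^{n_1+\dots+n_m}\qquad\text{if }m\max_in_i\le P,\tag{3.2}$$

$$\omega(Z_n^p)\le(C_0\theta^n)^{2p}\qquad\text{if }2pn\le P.\tag{3.3}$$

The proof occupies this section and the next.

**Diagrams.** Expand the left sides by Wick's rule. For (3.3), first use that the anticommutator of two odd words is a signed sum over single contractions between the words, multiplied by the remaining letters.

Each term is a *diagram*: a collection of trees with a pairing of their leaves, in which every $a$ is paired with an $a^*$. A pair has one momentum. It contributes a factor from the finite family
$$h^l,\quad h^lF,\quad h^l(1-F)\qquad(|l|\le2).$$
Choose an even $\mu\in\ell^1(\mathbb Z^d)$ that dominates the absolute values of the Fourier coefficients of all these functions.

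Expand the pair factors, and $W_0$ at each vertex, in Fourier series. For fixed Fourier modes and fixed vertex times, the momentum sum factorizes as $\mathcal I_1\mathcal I_2$. Here $\mathcal I_j$ is the contraction of the tensors $V(t_v)$ of group $j$ along the diagram, with shifts on the edges and with $f_j$ or $\bar f_j$ at the roots.

Let $\mu_j$ and $\mathsf w_j$ be the marginals of $\mu$ and $|\widehat W_0|$ on group $j$. Suppose the time of each vertex $v$ is restricted to an interval $I_v$. Use $|\mathcal I_1\mathcal I_2|\le\frac12(|\mathcal I_1|^2+|\mathcal I_2|^2)$ and drop the time ordering. A diagram with $n$ vertices is then bounded in absolute value by

$$\frac12\sum_{j=1}^2\ \sum_{(\alpha_v),(y_e)}\ \prod_v\mathsf w_j(\alpha_v)\prod_{\text{pairs }e}\mu_j(y_e)\ \mathcal A_j,\qquad\mathcal A_j=\lambda^n\int_{\prod_vI_v}|\mathcal I_j|^2\prod_vdt_v .\tag{3.4}$$

The number $\mathcal A_j\ge0$ is exactly the contraction of the doubled vertices $X_{I_v}$ along the same diagram, with doubled shifts and doubled root vectors.

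**The Gaussian model.** Fix $j$ and take every $I_v=[0,t]$. Put $V_\alpha=e^{i\sum_a\alpha_a\cdot k_a}V$ and define

$$\mathbb X=\sum_\alpha\mathsf w_j(\alpha)\,\lambda\int_0^tV_\alpha(s)\otimes\overline{V_\alpha(s)}\,ds,\qquad S(k,k')=1+\sum_y\mu_j(y)e^{iy\cdot(k-k')}.$$

Let $g$ be a standard complex Gaussian vector in $\mathbb C^M$. For the tree consisting of one leaf, put $u(\xi)=S(\xi)g(\xi)$. For a tree $\mathfrak t$ with subtrees $\mathfrak t_2,\mathfrak t_3,\mathfrak t_4$, put

$$u_{\mathfrak t}(\xi_1)=\sum_{\xi_2,\xi_3,\xi_4}\mathbb X_{\xi_1\xi_2\xi_3\xi_4}\,\overline{u_{\mathfrak t_2}(\xi_2)}\,u_{\mathfrak t_3}(\xi_3)\,u_{\mathfrak t_4}(\xi_4).\tag{3.5}$$

Let $u^{(n)}$ be the sum over trees with $n$ vertices. To $\varphi^{(n)}$ associate the random variable
$$U^{(n)}=\sum_\xi(f_j\otimes\bar f_j)(\xi)\,u^{(n)}(\xi),$$
or its conjugate if $\varphi$ is an adjoint.

The Gaussian Wick rule produces the same diagrams as the fermionic one. Each pair now contributes $S^2$. This is a combination of doubled shifts $e^{iy\cdot(k-k')}$ whose coefficients are at least $\mu_j(y)$. Since all $\mathcal A_j$ are nonnegative, (3.4) gives

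$$\Big|\omega\Big(\prod_i\varphi_i^{(n_i)}\Big)\Big|\le\max_j\mathbb E\prod_iU_i^{(n_i)},\qquad\omega(Z_n^p)\le\max_j\mathbb E\big[\Gamma(U^{(n)})^p\big].\tag{3.6}$$

Here $\Gamma(U)=\sum_\xi\big(|\partial U/\partial g(\xi)|^2+|\partial U/\partial\bar g(\xi)|^2\big)$ is the sum over single contractions between $U$ and $\bar U$.

## 4. Estimates for the Gaussian model

For a random vector or operator, $\|\cdot\|_p$ denotes the $L^p$ norm of its norm.

### 4.1 A matrix inequality

The leading term in the following bound has no logarithmic factor. This is what lets us reach a fixed kinetic time.

**Lemma 6.** *Let $X_{abij}$, with indices in $\{1,\dots,M\}$, have all $1|3$ flattenings of norm at most $\sigma$ and all $2|2$ flattenings of norm at most $z$. Let $Y_{ab}=\sum_{i,j}X_{abij}g_ig_j'$, where $g,g'$ are independent standard real Gaussian vectors. For every integer $p\ge1$,*
$$\|Y\|_{2p}\le6M^{1/(2p)}(\sigma+pz).$$

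*Proof.* Represent $g_i=c_i+c_i^*$ and $g_j'=d_j+d_j^*$ on bosonic Fock space, so that $\mathbb E$ is the vacuum expectation. Let $X_{ij}$ be the matrix $(X_{abij})_{a,b}$. Split $Y=Y_{++}+Y_{+-}+Y_{-+}+Y_{--}$, where $+$ marks a creation operator. We bound each part on vectors with at most $p$ quanta of each kind.

First,
$$|\langle\Phi,Y_{+-}\Psi\rangle|=\Big|\sum X_{abij}\langle c_i\Phi_a,d_j\Psi_b\rangle\Big|\le z(p+1)^{1/2}p^{1/2}\|\Phi\|\|\Psi\|.$$
If $\Phi$ also has at most $p$ quanta of each kind, the constant is $pz$. The same holds for $Y_{-+}$.

Next,
$$Y_{++}^*Y_{++}=\sum X_{ij}^*X_{kl}\,(\delta_{ik}+c_k^*c_i)(\delta_{jl}+d_l^*d_j).$$
The term with two deltas has norm at most $\sigma^2$.

The term with no delta is governed by the matrix $\sum_a\bar X_{abij}X_{ab'kl}$ from $(b',i,j)$ to $(b,k,l)$. This is the composition of $(i,j)\to(a,b)$ and $(a,b')\to(k,l)$. The term therefore has norm at most $p^2z^2$.

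Consider the term with only $\delta_{jl}$; the remaining term is symmetric. On the sector with $q\le p$ quanta of the first kind, it equals $\sum_{m=1}^q\eta_m$. Here $\eta_m$ acts on the matrix index and the $m$-th quantum by the self-adjoint matrix
$$\eta_{(b,k),(b',i)}=\sum_{a,j}\bar X_{abij}X_{ab'kj}.$$
Composing $b'\to(a,k,j)$ with $(a,j,i)\to b$ gives $\|\eta\|\le\sigma^2$. Each $1|3$ flattening of $\eta$ is the composition of a $1|3$ and a $2|2$ flattening of $X$, so it has norm at most $\sigma z$.

For $m\neq m'$, the product $\eta_m\eta_{m'}$ has entries $\sum_{b'}\eta_{(b,k),(b',i)}\,\eta_{(b',k'),(b'',i')}$. It is the composition of $i\to(b,k,b')$ and $(b',b'',i')\to k'$. Hence $\|\eta_m\eta_{m'}\|\le\sigma^2z^2$. The Cotlar–Stein lemma gives $\|\sum_m\eta_m\|\le\sigma^2+p\sigma z$.

It follows that $\|Y_{++}\|^2\le3(\sigma+pz)^2$. Taking adjoints gives the same bound for $Y_{--}$. So the compression of $Y$ to at most $p$ quanta of each kind has norm at most $6(\sigma+pz)$. A vacuum expectation of $2p$ factors involves only this compression. Therefore $\mathbb E\operatorname{tr}(Y^*Y)^p\le M(6(\sigma+pz))^{2p}$. ∎

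### 4.2 One vertex

We use two standard facts. Let $g'$ be an independent copy of $g$, and let $\mathrm d$ denote the real derivative. The Maurey–Pisier inequality [P] states that, for $p\ge1$,

$$\|\Phi(g)-\mathbb E\Phi(g)\|_p\le\tfrac\pi2\,\|\mathrm d\Phi(g)\,g'\|_p.\tag{4.1}$$

Here $\Phi$ takes values in a finite-dimensional normed space and is locally Lipschitz, with derivative of polynomial growth. Second, for deterministic real-linear maps $B$ and $\Lambda$,

$$\|\Lambda Bg\|_p\le\|B\|\,\|\Lambda g\|_p .\tag{4.2}$$

Indeed, if $\|B\|\le1$, then $g$ has the law of $Bg+(1-BB^{\mathsf T})^{1/2}g'$, and Jensen's inequality applies.

Let $\mathcal B(u,u')$ be the real-linear operator obtained by inserting $u,u'$ into any two of the three arguments of (3.5). Let $\kappa$ be the maximum of $\|\mathcal B(g,g')\|_P$ over these choices.

**Lemma 7.** $\kappa\le C(\sqrt{T_0}+\nu)$.

*Proof.* Shifts are unitary and $\mathsf w_j$ is summable. By Lemma 3(c), $\mathbb X$ satisfies the hypotheses of Lemma 6 with $\sigma=C\sqrt{T_0}$ and $z=C\zeta$. Splitting $g,g'$ into real and imaginary parts costs a constant. In case (A), take $2p=P$. Then $M^{1/P}\le2$ and $P\zeta\le16\nu$, which proves the claim.

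In case (B), take $p=\lceil\log M\rceil$. Since $\zeta\log M\to0$, this gives $\mathbb E\|\mathcal B(g,g')\|\le C\sqrt{T_0}$. It remains to bound the fluctuations.

For $u\in\mathbb C^M$, let $u(s,x)$ be its free evolution in position space, with dispersion relation $\pm(E(k)-E(k'))$. By (2.2), this evolution has $\ell^1\to\ell^\infty$ norm at most $C\langle s\rangle^{-2}$. By interpolation its $\ell^{3/2}\to\ell^3$ norm is at most $C\langle s\rangle^{-2/3}$. The $TT^*$ argument and the Hardy–Littlewood–Sobolev inequality give the Strichartz estimate
$$\int_0^t\sum_x|u(s,x)|^3ds\le C\|u\|^3 .$$

Expand $D$ into shifts, write the vertex in position space, and apply Hölder's inequality. This gives
$$\|\mathcal B(g,u)\|+\|\mathcal B(u,g)\|\le C\lambda\,g_*\|u\|,\qquad g_*=\sup_{s\le t,\,x,\,\pm}|g(s,x)|.$$
Both $g(s,x)$ and $\partial_sg(s,x)$ are Gaussian with bounded variance. The Sobolev inequality on unit time intervals gives
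$$\|g_*\|_P\le C\sqrt P\,(M\lambda^{-2})^{1/P}\le C\sqrt P.$$
The scalar function $(g,g')\mapsto\|\mathcal B(g,g')\|$ has gradient at most $C\lambda(g_*+g_*')$. By (4.1), its fluctuation in $L^P$ is at most $C\lambda P\le C\nu$. ∎

### 4.3 All trees

**Lemma 8.** *For a tree $\mathfrak t$ with $n\le P$ vertices,*
$$\|\mathrm du_{\mathfrak t}\|_{P/n}\le\|S\|_\infty^{2n+1}(15\kappa)^n,$$
*where $\mathrm du_{\mathfrak t}$ is measured in operator norm and $P/0=\infty$.*

*Proof.* We use induction on $n$; the case $n=0$ is clear. The derivative of (3.5) is a sum of three terms $\mathcal B(u_1,u_2)\,\mathrm du_3$. Here $u_1,u_2,u_3$ belong to the three subtrees in some order, with sizes $n_1,n_2,n_3$. Put $\ell_i=\|\mathrm du_i\|_{P/n_i}$.

We claim that $\mathbb E\,\mathcal B(u_1,u_2)=0$. Multiplying $g(\xi)$ by $e^{i\vartheta+ix\cdot\xi}$ preserves its law and multiplies every $u_i(\xi)$ by the same factor. Hence $\mathbb E\,u_1(\xi)u_2(\xi')=0$, and $\mathbb E\,\overline{u_1(\xi)}u_2(\xi')=0$ unless $\xi=\xi'$. The terms with $\xi=\xi'$ vanish by (2.1).

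Let $p=P/(n_1+n_2+1)$ and $q=P/(n_2+1)$. By (4.1),
$$\|\mathcal B(u_1,u_2)\|_p\le\tfrac\pi2\big(\|\mathcal B(\mathrm du_1\,g',u_2)\|_p+\|\mathcal B(u_1,\mathrm du_2\,g')\|_p\big).$$
By (4.2), applied conditionally on $g$, and Hölder's inequality, the first norm is at most $\ell_1\|\mathcal B(g',u_2)\|_q$.

The polynomial $u_2$ is odd, so $\mathbb Eu_2=0$. Apply (4.1) conditionally on $g'$, with a third copy $g''$, and then apply (4.2):
$$\|\mathcal B(g',u_2)\|_q\le\tfrac\pi2\|\mathcal B(g',\mathrm du_2\,g'')\|_q\le\tfrac\pi2\,\ell_2\,\kappa .$$
The second norm is treated in the same way. A final use of Hölder's inequality gives
$$\|\mathrm du_{\mathfrak t}\|_{P/n}\le6(\pi/2)^2\kappa\,\ell_1\ell_2\ell_3\le15\kappa\,\ell_1\ell_2\ell_3.\qquad∎$$

*Proof of Proposition 5.* Summing over trees, Lemmas 7 and 8 give $\|\mathrm du^{(n)}\|_{P/n}\le C\theta^n$. By (4.1), $\|U^{(n)}\|_m\le C\sqrt m\,\theta^n$ whenever $mn\le P$. Also $\Gamma(U^{(n)})\le2\|\mathrm du^{(n)}\|^2$ pointwise. Insert these bounds in (3.6) and use Hölder's inequality. ∎

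From now on $\nu$ and $T_0$ are so small that $\theta\le1/4$. We keep $\nu$ fixed and will decrease $T_0$ further.

## 5. The remainder

Write $\|O\|_\omega=\omega(O^*O)^{1/2}=\|O\rho^{1/2}\|_{\rm HS}$. Left multiplication by an exact field is a contraction in this norm. Right multiplication need not be. We therefore keep exact fields on the left and truncated fields on the right.

**Lemma 9.** *Let $N'\le N$ and $4mN'\le P$. For fields $\varphi_1,\dots,\varphi_m$ at a common time, put $\tilde\varphi_i=\sum_{n\le N'}\varphi_i^{(n)}$. Then*
$$\|\varphi_1\cdots\varphi_m-\tilde\varphi_1\cdots\tilde\varphi_m\|_\omega\le C_m\sum_i\|\varphi_i-\tilde\varphi_i\|_\omega+C_m2^{-N}.$$

*Proof.* Let $\Delta_m$ be the difference on the left. Then
$$\Delta_m=\varphi_1\cdots\varphi_{m-1}(\varphi_m-\tilde\varphi_m)+\Delta_{m-1}\tilde\varphi_m .$$
By induction on $m$, it suffices to show

$$\|\Delta_{m-1}\tilde\varphi_m\|_\omega\le C\|\Delta_{m-1}\|_\omega+C_m2^{-N}.\tag{5.1}$$

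We have $\tilde\varphi_m\rho^{1/2}=\rho^{1/2}\sum_{n\le N'}b^{(n)}$. For $n\ge1$, let $K_n=C_0(2\theta)^n$, and let $\Pi_n$ be the spectral projection $\mathbf 1(Z_n\le K_n^2)$. Since $b^{(n)}b^{(n)*}\le Z_n$, we have $\|\Pi_nb^{(n)}\|\le K_n$. Thus $b^{(0)}+\sum_n\Pi_nb^{(n)}$ has norm at most $C$. It contributes the first term in (5.1).

For the rest, put $B_n=(1-\Pi_n)b^{(n)}$ and $Q_n=(1-\Pi_n)Z_n$, so that $B_nB_n^*\le Q_n$. Apply (3.3) with $p=\lfloor8N/n\rfloor$. Then $p\ge8$ and $pn\ge7N$, so
$$\omega(Q_n^2)\le K_n^{4-2p}\omega(Z_n^p)\le K_n^4\,4^{-np}\le C4^{-7N}.$$
For any operator $O$, Cauchy–Schwarz gives
$$\|O\rho^{1/2}B_n\|_{\rm HS}^2\le\operatorname{tr}(\rho^{1/2}O^*O\rho^{1/2}Q_n)\le\omega((O^*O)^2)^{1/2}\,\omega(Q_n^2)^{1/2}.$$
Apply this to the two products that make up $\Delta_{m-1}$. The exact product has norm at most $1$. For the truncated product, $\omega((O^*O)^2)\le C_m$ by (3.2). The sum over $n$ is at most $C_mN2^{-7N/2}$, which proves (5.1). ∎

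**Proposition 10.** *If $T_0$ is small enough, every field at a time $t\le T_0\lambda^{-2}$ satisfies*
$$\Big\|\varphi-\sum_{n\le N}\varphi^{(n)}\Big\|_\omega\le L^{d/2}\,2^{-N/2}.$$

*Proof.* In position space the Heisenberg equation reads
$$i\partial_ta_x=(Ea)_x+\lambda\sum_{y_1,y_2,y_3}w(y_1,y_2,y_3)\,a^*_{x+y_1}a_{x+y_2}a_{x+y_3}.$$
Here $E$ acts as a Fourier multiplier, and $\sum|w|\le C$ because $W$ has bounded Wiener norm.

The truncation $\tilde a_x=\sum_{n\le N}a_x^{(n)}$ solves this equation up to the cubic terms whose orders satisfy $n_i\le N$ and $n_1+n_2+n_3\ge N$. By (3.2) with $m=6$, this residual and its adjoint have $\omega$-norm at most
$$C\lambda\sum_{n\ge N}(n+1)^2\theta^n\le C\lambda2^{-N}.$$

Define
$$e(t)^2=L^{-d}\sum_x\big(\|a_x(t)-\tilde a_x(t)\|_\omega^2+\|a_x(t)^*-\tilde a_x(t)^*\|_\omega^2\big).$$
The free evolution acts by a unitary matrix on the index $x$, so it preserves this norm. Duhamel's formula and Lemma 9, with $m=3$ and $N'=N$, give
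$$e(t)\le C\lambda\int_0^t\big(e(s)+2^{-N}\big)\,ds.$$
Hence $e(t)\le2^{-N}e^{CT_0/\lambda}$. Since $N=\lfloor\nu/\lambda\rfloor$, this is at most $2^{-N/2}$ once $T_0$ is small compared with $\nu$. Cauchy–Schwarz in $x$ finishes the proof. ∎

## 6. Diagrams of fixed order

By Propositions 5 and 10, it remains to find the limit of each fixed order.

Consider a connected graph $G$ with four-valent vertices and at least two univalent roots. Slots are joined as in Section 2, the edges carry fixed shifts, and the roots carry unit vectors. Each vertex is coloured *past* or *future*, meaning $I_v=[0,s]$ or $I_v=[s,s']$. Let $\mathcal A(G)$ be the doubled contraction $\mathcal A_j$ of (3.4), for either value of $j$.

Call $G$ *reducible* if it can be turned into a single edge by repeatedly replacing a melon whose two vertices have the same colour by an edge.

**Lemma 11.** *(a) $\mathcal A(G)\le\prod_vC(\lambda|I_v|^{1/2}+\zeta)$, uniformly in the shifts.*

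*(b) If $G$ is not reducible, then for fixed shifts $\mathcal A(G)\to0$ as $\lambda\to0$, uniformly in $s$, $s'$ and the root vectors.*

*Proof.* (a) A loop at a vertex makes $\mathcal A(G)$ vanish by (2.1). Suppose that removing a vertex leaves a component with no root. By parity, that component is attached by exactly two edges. One uses a slot in $\{1,2\}$ and the other a slot in $\{3,4\}$. Their momenta are equal by momentum conservation, so again $\mathcal A(G)=0$.

In all other cases, call one root the source, merge the other roots into a sink, and join source and sink by an auxiliary edge. The resulting graph is 2-connected. By the $st$-numbering theorem [LEC], its vertices can be ordered with the source first and the sink last, so that every other vertex has an earlier and a later neighbour.

Orient the edges of $G$ along this order. Every four-valent vertex then has in-degree $1$, $2$ or $3$, and Lemma 3(c) gives (a). The same bound holds, with an extra factor $\|\mathbf m\|_\infty$, if a multiplier $\mathbf m(k,k')$ is inserted on an edge.

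(b) We use induction on the number of vertices. We may assume that $G$ has an orientation as in (a).

*Suppose first that $G$ contains a melon.* Let $G'$ be the graph with the melon replaced by an edge. Then $\mathcal A(G)$ is the contraction of $G'$ with the multiplier
$$\mathbf m(k,k')=\lambda^2\iint\Sigma(t_u-t_v,k)\,\overline{\Sigma(t_u-t_v,k')}\,dt_u\,dt_v$$
on that edge. If the two colours differ, Lemma 3(b) gives $\|\mathbf m\|_\infty\le C\lambda^2\log(1/\lambda)$, and we are done.

If the colours agree, $G'$ is not reducible. The region $|t_u-t_v|>R$ contributes at most $C/R$ to $\mathbf m$. For $|\tau|\le R$, $\Sigma$ converges uniformly to a continuous function, as in Lemma 4. So, up to an arbitrarily small uniform error, $\mathbf m$ is a combination with bounded coefficients of a fixed finite set of functions $e^{iy\cdot k-iy'\cdot k'}$.

By Cauchy–Schwarz in the time variables, each such function contributes at most the geometric mean of two values of $\mathcal A(G')$ with fixed shifts. These tend to zero by the induction hypothesis.

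*Suppose now that $G$ has no melon.* A vertex of in-degree $2$ contributes a factor $C\zeta\to0$, so assume there is none. If all in-degrees are $1$, the last vertex is joined to three roots. Treating one of them as a second source gives that vertex in-degree $2$.

Otherwise, let $v$ be the first vertex of in-degree $3$. The earlier vertices form a rooted tree. Let $\mathcal T$ be its smallest subtree containing the in-neighbours of $v$, and let $w$ be the first vertex of $\mathcal T$. Since there is no melon, $\mathcal T$ has at least two vertices.

The block $\mathcal T\cup\{v\}$ has a single incoming edge, which enters at $w$. Its vertices can therefore be made consecutive in the order. It suffices to show that its norm, as a map from that edge to its outgoing edges, tends to zero. There are three cases.

1. Some childless vertex $u$ of $\mathcal T$ is joined to $v$ by exactly one edge. Reverse that edge. The block stays acyclic, and $u$ and $v$ now have in-degree $2$.

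If case 1 does not occur, $\mathcal T$ is a path from $w$ to a vertex $u$, with two edges from $u$ to $v$ and one from $w$ to $v$.

2. The parent $u'$ of $u$ is not $w$. Reverse the edge $u'u$ and both edges $uv$. The block stays acyclic. Now $v$ has in-degree $1$, while $u$ and $u'$ have in-degree $2$.

3. The block is the triangle $w,u,v$. Consider first the region $|t_u-t_v|>R$. By Lemma 3(b), the doubled and integrated pair $u,v$ has norm at most $C/R$, and $w$ has norm at most $C$.

   In the region $|t_u-t_v|\le R$, write the phase of the undoubled block as
   $$(t_w-t_u)\Omega_w+(t_v-t_u)\Omega_v+t_u(\Omega_w+\Omega_u+\Omega_v).$$
   The last term is independent of the two loop momenta. Apply Lemma 3(a) to the loop through $w$, with the second term included in $\varphi$. Each entry of the block is at most $C_RL^{-r}\gamma(t_w-t_u)$, and its four outer momenta obey momentum conservation. Its $1|3$ norm is therefore at most $C_R\gamma(t_w-t_u)$.

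   After doubling and integration, this region contributes at most $C_R\lambda^3\lambda^{-2}\int\gamma^2\le C_R\zeta$. Let $\lambda\to0$ and then $R\to\infty$. ∎

The weights in (3.4) are summable and independent of $\lambda$. By dominated convergence, both parts of Lemma 11 hold for the original fermionic diagrams.

## 7. Proof of the main results

### The momentum distribution

Let
$$n^{(m)}(t,k)=\sum_{m_1+m_2=m}\omega\big(\psi_k^{(m_1)}(t)^*\psi_k^{(m_2)}(t)\big).$$
Decrease $T_0$ so that the Taylor series of $F_T$ converges uniformly on $[0,T_0]$. Define $F^{(m)}(T)$ by $F_{z^2T}=\sum_mz^mF^{(m)}(T)$. Writing $[z^m]$ for the coefficient of $z^m$, we have $F^{(0)}=F$ and, for $m\ge1$,

$$F^{(m)}(T)=\int_0^T[z^{m-2}]\,\mathcal C\Big(\sum_lz^lF^{(l)}(T')\Big)\,dT'.\tag{7.1}$$

We prove by induction on $m$ that

$$n^{(m)}(T\lambda^{-2},k)\to F^{(m)}(T,k)\quad\text{uniformly in }T\le T_0\text{ and }k.\tag{7.2}$$

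The case $m=0$ is trivial. Fix $\varepsilon>0$ and an interval $I=[s,s']$ of length $\varepsilon\lambda^{-2}$. Split every time integral in $n^{(m)}(s',k)$ at $s$. All the diagrams are connected, because each of the two trees has an odd number of leaves. We sort them by their number of future vertices.

- Diagrams with no future vertex sum to $n^{(m)}(s,k)$.
- Diagrams with one future vertex are not reducible, and contribute $o(1)$.
- Diagrams with at least three contribute $O(\varepsilon^{3/2})+o(1)$, by Lemma 11(a).

The diagrams with two future vertices sum to the term of order $m-2$ in $\omega(Q(\psi(s)))$. Here $Q$ is the polynomial of degree six that gives the second-order term in the evolution of $a_k^*a_k$ over $I$. Each of its six factors is expanded into a past tree. Call a pairing *factorized* if it groups these six trees into three pairs with no contractions between different pairs.

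A pairing that is not factorized gives a connected component of past vertices with at least four outgoing edges. Such a component survives the removal of past melons. While it exists, the two future vertices cannot form a melon. Indeed, the future vertices and the two roots have ten half-edges in total. A melon would use six, and an edge from a root to a future vertex uses two more, leaving only two. So these diagrams are not reducible, and they contribute $o(1)$.

Each past tree has an odd number of leaves, so the factorized pairings sum to the fermionic Wick formula for $Q$ in terms of the two-point functions at time $s$. Order by order, these are $n=\sum_ln^{(l)}(s)$ and $1-n$, because the exact fields satisfy the anticommutation relations.

To evaluate this Wick formula, take a quasi-free state with occupation numbers $n$. Let $\mathsf V$ be the interaction term of $H$, in the interaction picture, integrated over $I$. The state commutes with $a_k^*a_k$. By unitarity at second order, $Q$ has the same expectation as $\mathsf Va_k^*a_k\mathsf V-a_k^*a_k\mathsf V^2$. Every nonzero term of $\mathsf V$ involves four distinct momenta. With $k_1=k$, the expectation is therefore

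$$\frac{\lambda^2}{2L^{2d}}\sum_{k_2,k_3}|W|^2\Big|\int_Ie^{i\tau\Omega}d\tau\Big|^2\,\mathcal U(n).$$

This is an identity between polynomials in the numbers $n(k)$, so it also holds for formal series. Lemma 4 and the induction hypothesis now give

$$n^{(m)}(s')-n^{(m)}(s)=\varepsilon\,[z^{m-2}]\,\mathcal C\Big(\sum_lz^lF^{(l)}(\lambda^2s)\Big)+O(\varepsilon^{3/2})+o(1),$$

uniformly in $s$ and $k$. Sum this over consecutive intervals. A final shorter interval contributes $O(\varepsilon^{1/2})+o(1)$ by Lemma 11(a). Let $\lambda\to0$ and then $\varepsilon\to0$. Comparison with (7.1) proves (7.2).

By Proposition 10 and (3.2), for every fixed $m_0$,
$$\Big|\omega(\psi_k(t)^*\psi_k(t))-\sum_{m\le m_0}n^{(m)}(t,k)\Big|\le C\sum_{m>m_0}(m+1)4^{-m}+o(1),$$
uniformly in $t$ and $k$. Let $\lambda\to0$ and then $m_0\to\infty$. This proves (1.2).

### Local observables

It suffices to treat a product of $m$ fields $a_x(t)$ and $a_x(t)^*$. Truncate each field at a fixed order $N'$. By Proposition 10, (3.2) and Lemma 9, the expectation changes by at most $C_m2^{-N'}+o(1)$.

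A connected diagram with four or more roots is not reducible. By Lemma 11, only the diagrams in which every component has two roots survive as $\lambda\to0$. They sum to the Wick formula in the truncated two-point functions. These are within $C2^{-N'}+o(1)$ of the exact two-point functions, which converge to those of $\omega_{F_T}$ by (1.2). Letting $N'\to\infty$ proves (1.3) and completes the proof of Theorem 1. ∎

### Proof of Corollary 2

We may assume that $O$ is even. Take $L=\lceil\lambda^{-4}\rceil$, and let $O_t$ be the evolution of $O$ under the Hamiltonian restricted to a box of side $\ell=\lceil\lambda^{-3}\rceil$ centred at the origin. The Lieb–Robinson bound for finite-range fermionic interactions [NSY] shows that both the infinite-volume evolution and the periodic evolution of $O$ are within $C_Oe^{Ct-c\ell}$ of $O_t$ in norm. This tends to zero.

On the box, the two initial states are quasi-free. Since $F$ is smooth, the entries of their covariance matrices differ by $O(L^{-q})$ for every $q$. By Wick's rule, the derivative of a quasi-free expectation of $O_t$ with respect to one covariance entry is, up to sign, the expectation of $\{a_y^*,[a_x,O_t]\}$. It is therefore at most $4\|O\|$.

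Interpolating linearly between the two covariances, the expectations of $O_t$ differ by $O(\ell^{2d}L^{-q})$, which tends to zero for large $q$. The corollary now follows from (1.3). ∎
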